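\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\DD}{\mathcal D}
\newcommand{\HH}{\mathcal H}
\newcommand{\KK}{\mathcal K}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Km}{Km}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Bianchi Groups in $\SO(3)$ and $\PSL_2(\RR)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
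\keywords{Bianchi Group, Faithful Representation, K3 Surface}
\subjclass{20H10, 57K32, 14J28}

\begin{abstract}
Every non-cocompact arithmetic Kleinian group has a subgroup of finite index that embeds in $\SO(3)$, in $\PSL_2(\RR)$ and in $\PSL_2(\QQ_p)$ for all $p$. The embeddings are actions on rational curves in K3 surfaces.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about embedding lattices of $\PSL_2(\CC)$, as abstract groups, in the smaller groups $\SO(3)$ and $\PSL_2(\RR)$.

Let $\OO_d$ be the ring of integers of $\QQ(\sqrt{-d})$, where $d\ge 1$ is squarefree. The groups $\PSL_2(\OO_d)$ are the {\em Bianchi groups}. Up to conjugacy and commensurability they are all the non-cocompact arithmetic lattices of $\PSL_2(\CC)$ \cite[Theorem 8.2.3]{MR}.

It is not known which hyperbolic $3$-manifold groups embed, or virtually embed, in $\PSL_2(\RR)$ or $\SO(3)$. For $\PSL_2(\RR)$, this problem comes up in the search for faithful smooth and analytic actions of these groups on the circle \cite[Section 4]{BKKT}, \cite[Section 1.1]{KKM}. We settle the virtual problem for all cusped arithmetic manifolds:

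\begin{Theorem}\label{THM1}
Every non-cocompact arithmetic lattice in $\PSL_2(\CC)$ has a subgroup of finite index which embeds
\begin{itemize}
\item in $\SO(3)$, and
\item in $\PSL_2(k)$ for every local field $k$ of characteristic $0$, in particular in $\PSL_2(\RR)$.
\end{itemize}
\end{Theorem}

For a lattice $\Gamma\subset\PSL_2(\CC)$, two sources of faithful real representations are known.
\begin{itemize}
\item If the invariant trace field of $\Gamma$ has a real place, Galois conjugation virtually embeds $\Gamma$ in $\SO(3)$ or in $\PSL_2(\RR)$, according as the invariant quaternion algebra ramifies or splits there \cite{MR,Cal}. For arithmetic $\Gamma$ this never gives $\PSL_2(\RR)$, and for Bianchi groups there is no real place.
\item If $\Gamma$ is torsion free and has cusps, its inclusion in $\PSL_2(\CC)$ deforms, and a very general point of this {\em canonical component} of the character variety is faithful. It is then enough to find a smooth real point on that component. This can be done in examples, such as the figure eight knot \cite{HLM}. For knots in general the question was raised by Chinburg, Reid and Stover \cite{CRS}. The difficulty is that real points lie far from the hyperbolic structure, where the canonical component is hard to recognize.
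\end{itemize}

We follow the second route, with a connected period domain of K3 surfaces providing the path from the hyperbolic structure to the real points. Here is the precise result behind Theorem \ref{THM1}.

\begin{Theorem}\label{THM2}
Let $n\ge 1$ and let $\Gamma\subset \PSL_2(\ZZ[\sqrt{-n}])$ be the image of the group of matrices congruent to $1$ modulo $2$.
\begin{enumerate}
\item Let $H=\SO(3)$ or $H=\PGL_2(\RR)$. There are uncountably many injective homomorphisms $\rho:\Gamma\to H$ such that the sets $\{\tr^2\rho(\gamma):\gamma\ne 1\}$ are pairwise disjoint and do not contain $4$.
\item Let $k$ be a field of characteristic $0$. Suppose that there is a cyclic isogeny $E\to E'$ of degree $N=n(4n+1)$ between elliptic curves over $k$, such that $j(E)$ is transcendental over $\QQ$ and all $2$-torsion points of $E$ and $E'$ are $k$-rational. Then $\Gamma$ embeds in $\PGL_2(k)$.
\end{enumerate}
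\end{Theorem}

The hypothesis of (2) holds for every local field of characteristic $0$. Indeed, take the Tate curves with parameters $q^2$ and $q^{2N}$ and the isogeny $z\mapsto z^N$, where $0<|q|<1$ and $q$ avoids a countable set. Since $\PGL_2(k)/\PSL_2(k)$ is killed by $2$, and the squares in a finitely generated group generate a subgroup of finite index, Theorem \ref{THM1} follows from Theorem \ref{THM2}. Part (1) also shows that these lattices are virtually {\em flexible} in the sense of Kim, Koberda and Mj \cite{KKM}.

For most $d$ there is no need to pass to a subgroup:

\begin{Theorem}\label{THM3}
Let $d\ge 1$ be squarefree with $3\nmid d$. Then
\begin{itemize}
\item if $d\not\equiv 35\pmod{40}$, $\PSL_2(\OO_d)$ embeds in $\SO(3)$, and
\item if $d\equiv 7\pmod 8$, $\PSL_2(\OO_d)$ embeds in $\PGL_2(\RR)$.
\end{itemize}
\end{Theorem}

Some hypothesis on $d$ is needed. The group $\PSL_2(\OO_3)$ contains a nonabelian $\ZZ^2\rtimes\ZZ/3\ZZ$, which embeds in neither target, and $\PSL_2(\OO_1)$ contains $A_4$, which does not embed in $\PGL_2(\RR)$. We do not know whether the conditions in Theorem \ref{THM3} are sharp. Our method says nothing about cocompact or non-arithmetic lattices.

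The idea of restricting the automorphisms of a surface to an invariant rational curve goes back to Coble; see \cite{Pie}. Allcock and Dolgachev \cite{AD} used it to identify the automorphism group of a particular Coble surface with a group of rotations. Hashimoto and Oda \cite{HO} realize congruence subgroups of Bianchi groups as automorphism groups of K3 surfaces, and study deformations of Kummer surfaces in this connection.

\subsection*{Conventions}

We write $\tr^2 g=(\tr g)^2/\det g$ for $g\in\PGL_2(\CC)$. A {\em root} is a lattice vector of square $-2$. The following facts about complex K3 surfaces are used freely \cite[Chapters 6--8]{Huy}.
\begin{itemize}
\item (Torelli) A Hodge isometry on $H^2(\,\cdot\,,\ZZ)$ taking a K\"ahler class to a K\"ahler class is induced by a unique isomorphism.
\item Every point of the period domain is the period of a marked K3 surface. The period map identifies the base of a universal deformation with an open subset of the period domain.
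\item The walls $r^\perp$, for roots $r\in\NS(X)$, are locally finite in $\{x\in H^{1,1}(X,\RR):x^2>0\}$ and cut it into chambers. One chamber is the K\"ahler cone. The group generated by $-1$ and the reflections in these roots is transitive on chambers.
\end{itemize}

\section{Kummer Surface $\Km(\CC^2/\OO^2)$}

Let $\OO\subset\CC$ be an order in an imaginary quadratic field $K$, let $A=\CC^2/\OO^2$ and let $X_0=\Km(A)$ be the minimal resolution of $A/\pm1$. The group $G=\PSL_2(\OO)$ acts on $X_0$, and hence on $\Lambda=H^2(X_0,\ZZ)$. For $a\in A[2]$, let $C_a\subset X_0$ be the exceptional curve over $a$ and let $c_a$ be its class. We put $c=c_0$. The group $G$ permutes the $C_a$, and its action on $C_0=\PP(\CC^2)$ is the inclusion $G\subset\PGL_2(\CC)$.

We need the following properties of $\Lambda$, all of them classical in substance \cite{Nik1}.

\begin{Proposition}\label{PROPKUM}
There is a $G$-stable orthogonal decomposition
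$$
\Lambda_\RR=\HH\oplus (T_0)_\RR\oplus\bigoplus_{a\in A[2]}\RR c_a,
$$
where $T_0$ is the transcendental lattice of $X_0$, with these properties.
\begin{enumerate}
\item $\HH$ is the space of Hermitian forms on $\CC^2$ with the natural action of $G$. It has signature $(1,3)$, and the set $\HH^+$ of positive definite forms is a component of $\{\ell\in\HH:\ell^2>0\}$.
\item $G$ acts trivially on $T_0$, and there is an additive isomorphism $\OO\to T_0$, $\mu\mapsto t_\mu$, with $t_\mu^2=4|\mu|^2$.
\item For $\ell\in\HH^+$, the only roots of $\Lambda$ orthogonal to $T_0$ and $\ell$ are the $\pm c_a$.
\item The sum of all sixteen $c_a$ lies in $2\Lambda$. No sum of four distinct $c_a$ does.
\item There is a set $P\subset A[2]\setminus\{0\}$ of ten points with $t_1+\sum_{a\in P}c_a\in2\Lambda$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Let $\beta:\widetilde A\to A$ be the blowup of $A[2]$ and let $\pi:\widetilde A\to X_0$ be the double cover. The map $\pi_*\beta^*:H^2(A,\ZZ)\to\Lambda$ is equivariant and doubles the intersection form. Its image is orthogonal to the $c_a$, and it takes the transcendental lattice of $A$ onto $T_0$. Let $\HH$ be the image of $H^{1,1}(A,\RR)$. This gives the decomposition and (1).

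Let $D$ be the discriminant of $\OO$. The dual of $\OO$ for the trace form is $\OO/\sqrt D$. So the integral classes on $A$ of type $(2,0)+(0,2)$ are the alternating forms
$$
x_\mu(u,v)=\operatorname{Tr}_{K/\QQ}\big(\mu\det(u,v)/\sqrt D\big),\qquad \mu\in\OO,
$$
on $\OO^2$. They are invariant under $\SL_2(\OO)$. The Pfaffian of $x_\mu$ is $|\mu|^2$, so $x_\mu^2=2|\mu|^2$. Setting $t_\mu=\pi_*\beta^*x_\mu$, we get (2).

A root orthogonal to $T_0$ is effective up to sign, by Riemann--Roch. Since $\ell$ comes from a K\"ahler class on $A$, it is positive on every irreducible curve other than the $C_a$. So a root as in (3) is an integral combination of the $c_a$, and (3) follows.

The curve $\sum C_a$ is the branch divisor of $\pi$, so its class is divisible by $2$. Half the sum of four $c_a$ would be a root violating (3). This gives (4).

The form $x_1$ is unimodular. Deform the complex structure of the real torus $A$ until $(A,x_1)$ is the Jacobian of a curve of genus $2$. This does not change $\Lambda$, $t_1$ or the $c_a$. A symmetric theta divisor through $0$ contains exactly six points of $A[2]$, and its image on the Kummer surface has class $\frac12(t_1-\sum c_a)$, summed over these six points. By (4), the other ten points form a set $P$ as in (5).
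\end{proof}

Now let $\Gamma\subset G$ be a subgroup of finite index, and let
$$
0\ne W\subset\bigoplus_{a\ne0}\QQ c_a
$$
be a subspace on which $\Gamma$ acts trivially. We put
$$
T=\Lambda\cap\big((T_0)_\QQ\oplus W\big)\hspace{12pt}\text{and}\hspace{12pt} I=\{a\in A[2]:c_a\perp W\}.
$$
Then $T$ has signature $(2,\dim W)$ and is fixed by $\Gamma$. The set $I$ is $\Gamma$-stable and contains $0$. Let $\DD$ be the connected component of
$$
\{\sigma\in\PP(T_\CC):\sigma^2=0,\ \sigma\cdot\bar\sigma>0\}
$$
that contains the period $\sigma_0$ of $X_0$. It is a complex manifold of dimension $\dim W$.

By a {\em model} over $\sigma\in\DD$ we mean a K3 surface $X$ with a marking $H^2(X,\ZZ)=\Lambda$ and period $\sigma$, such that
\begin{itemize}
\item[(M1)] the action of $\Gamma$ on $\Lambda$ is induced by an action on $X$,
\item[(M2)] $c_a$ is the class of a smooth rational curve for every $a\in I$, and
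\item[(M3)] K\"ahler classes of $X$ have positive product with $\HH^+$.
\end{itemize}
Thus $X_0$ is a model over $\sigma_0$. On any model, $\Gamma$ preserves the curve $C\cong\PP^1$ of class $c$. So we obtain a representation $\Gamma\to\PGL_2(\CC)$, well defined up to conjugacy.

All our results rest on the next two propositions.

\begin{Proposition}\label{PROPDEF}
There is an open set $\DD^\circ\subset\DD$, whose complement is a nowhere dense analytic subset, such that
\begin{enumerate}
\item over each $\sigma\in\DD^\circ$ there is exactly one model $X_\sigma$, and it has a K\"ahler class orthogonal to $T$;
\item near each point of $\DD^\circ\cup\{\sigma_0\}$, the representations $\rho_\sigma$ of $\Gamma$ on $C\subset X_\sigma$ are conjugate to the members of a holomorphic family of representations, and the member at $\sigma_0$ is the inclusion $\Gamma\subset\PGL_2(\CC)$;
\item for every $\gamma\ne1$ in $\Gamma$, the set $Z_\gamma=\{\sigma\in\DD^\circ:\rho_\sigma(\gamma)=1\}$ is a nowhere dense analytic subset of $\DD^\circ$.
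\end{enumerate}
\end{Proposition}

For $\delta\in T$ with $\delta^2=2$, let
$$
\DD_\delta=\DD\cap\{[\delta+iy]:y\in T_\RR,\ y\cdot\delta=0,\ y^2=2\}.
$$

\begin{Proposition}\label{PROPREAL}
Let $\delta\in T$ satisfy $\delta^2=2$ and let $\sigma\in\DD_\delta\cap\DD^\circ$. Then $\rho_\sigma(\Gamma)$ is conjugate
\begin{itemize}
\item into $\SO(3)$ if $\delta+c\in2\Lambda$, and
\item into $\PGL_2(\RR)$ if $\delta+c\notin2\Lambda$.
\end{itemize}
\end{Proposition}

We postpone the proofs to the next two sections and first draw the consequences.

\begin{Corollary}\label{CORFAITH}
Let $\delta\in T$ satisfy $\delta^2=2$. Then $\rho_\sigma$ is defined and injective for all $\sigma\in\DD_\delta$ outside a meager subset. In particular, $\Gamma$ embeds in $\SO(3)$ if $\delta+c\in2\Lambda$, and in $\PGL_2(\RR)$ otherwise.
\end{Corollary}

\begin{proof}
The vectors $y$ in the definition of $\DD_\delta$ form a hyperboloid of two sheets. Complex conjugation exchanges the two sheets, and also the two components of the period domain of $T$. So $\DD_\delta$ is one sheet. The points $[\delta+iy]$ with $y\in T_\CC$, $y\cdot\delta=0$ and $y^2=2$ form a smooth affine chart of the quadric $\sigma^2=0$, and $\DD_\delta$ is an open set of real points of this chart. Hence a nowhere dense analytic subset of an open set of $\DD$ meets $\DD_\delta$ in a nowhere dense subset of $\DD_\delta$. Apply this to $\DD\setminus\DD^\circ$ and to the countably many $Z_\gamma$, and use Baire's theorem.
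\end{proof}

\begin{proof}[Proof of Theorem \ref{THM2}(1)]
Here $\OO=\ZZ[\sqrt{-n}]$ and $\Gamma$ fixes $A[2]$ pointwise. Number the nonzero points of $A[2]$ from $1$ to $15$ and let $W$ be the span of $c_1,\dots,c_{15}$. The vectors
$$
\begin{aligned}
\delta_1&=4t_1+3c_1+3c_2+c_3+c_4+\dots+c_{15},\\
\delta_2&=2t_1+c_1+c_2+c_3+2c_4
\end{aligned}
$$
lie in $T$ and have square $2$. By Proposition \ref{PROPKUM}(4), $\delta_1+c\in2\Lambda$ and $\delta_2+c\notin2\Lambda$. So $\DD_{\delta_1}$ gives embeddings in $\SO(3)$, and $\DD_{\delta_2}$ gives embeddings in $\PGL_2(\RR)$.

For $\gamma\ne1$, the holomorphic function $f_\gamma(\sigma)=\tr^2\rho_\sigma(\gamma)$ on the connected manifold $\DD^\circ$ is not constant. Indeed, it takes a value in $[0,4)$ at a faithful point of $\DD_{\delta_1}$, and it tends to $\tr^2\gamma$ as $\sigma\to\sigma_0$. But if $\gamma$ is represented by $1+2m\in\SL_2(\OO)$, then $\tr(1+2m)=2(1-2\det m)$, so $|\tr^2\gamma|\ge4$.

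Therefore, given a countable set $\Sigma\subset\RR$ containing $4$, we have $f_\gamma(\sigma)\notin\Sigma$ for all $\gamma\ne1$ when $\sigma\in\DD_{\delta_i}$ avoids a meager subset. So every countable family of representations as in the statement can be enlarged, and a maximal one is uncountable.
\end{proof}

\section{Equivariant Deformations of the Kummer Surface}

This section proves Proposition \ref{PROPDEF}. We control the K\"ahler cone of a model by means of $\HH^+$, which consists of classes of type $(1,1)$ at every point of $\DD$.

Let $\Delta$ be the set of roots of $\Lambda$ that are orthogonal to some $\ell\in\HH^+$ and are different from $\pm c_a$ for all $a\in I$. We define
$$
\DD^\circ=\DD\setminus\bigcup_{r\in\Delta}r^\perp.
$$

\begin{Lemma}\label{LEMFINITE}
The sets $\DD\cap r^\perp$, for $r\in\Delta$, form a locally finite collection of hypersurfaces in $\DD$. In particular, $\DD^\circ$ is open, dense and connected.
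\end{Lemma}

\begin{proof}
Write $\Lambda_\RR=\HH\oplus T_\RR\oplus R$, where $R$ is negative definite, and write $r=r_\HH+r_T+r_R$ accordingly. If $r_T=0$, then $r=\pm c_a$ by Proposition \ref{PROPKUM}(3), and $a\in I$. This is excluded. So $r_T\ne0$, and $r^\perp$ does not contain $\DD$.

Since $r_\HH$ is orthogonal to a vector of $\HH^+$, we have $r_\HH^2\le0$, and therefore $r_T^2\ge-2$. If $r\cdot\sigma=0$, then $r_T$ lies in the negative definite space $T_\RR\cap\sigma^\perp$. So $r_T$ is bounded when $\sigma$ ranges over a compact set. As $r_T$ belongs to the dual lattice of $T$, only finitely many $r_T$ occur.
\end{proof}

\begin{Lemma}\label{LEMNEF}
On every model, $\HH^+$ lies in the closure of the K\"ahler cone.
\end{Lemma}

\begin{proof}
Write a K\"ahler class as $\kappa=h+\kappa'$ with $h\in\HH$ and $\kappa'\perp\HH$. By the Hodge index theorem $h^2>0$, and by (M3) $h\in\HH^+$.

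Let $L\subset\CC^2$ be a line defined over $K$. Since $\Gamma$ has finite index in $G$, it contains a unipotent element $\gamma=1+\nu$ with $\ker\nu=L$. The $\Gamma$-orbit of $\kappa'$ is finite, so the K\"ahler classes $m^{-2}(\gamma^m)^*\kappa$ converge to the Hermitian form $h(\nu\,\cdot\,,\nu\,\cdot\,)$. This form is positive semidefinite with kernel $L$. Such forms span a dense set of boundary rays of $\HH^+$, and the lemma follows by convexity.
\end{proof}

\begin{Lemma}\label{LEMLOCAL}
Every model $X$ over a point $\sigma\in\DD$ belongs to a holomorphic family of models over a neighborhood $U$ of $\sigma$. The actions on the curves of class $c$ form a holomorphic family of representations $\Gamma\to\PGL_2(\CC)$.
\end{Lemma}

\begin{proof}
Identify the base of the universal deformation of $X$ with an open subset of the period domain of $\Lambda$, and restrict the family to a small ball $U\subset\DD$ about $\sigma$. Each $\gamma\in\Gamma$ extends to the germ of the universal deformation, and it acts on the base as it acts on periods. It is therefore the identity on $U$. After shrinking $U$, a finite set of generators of $\Gamma$ acts fiberwise on the family. The relations of $\Gamma$ hold on each fiber, because they hold in cohomology. This gives (M1), and (M3) holds by continuity.

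For $a\in I$, the class $c_a$ stays of type $(1,1)$ over $U$, so the corresponding line bundle extends to the family. On $X$ it has $h^0=1$ and $h^1=0$, so its section extends too. After shrinking $U$ again, the zero locus is isomorphic to $U\times\PP^1$ over $U$. This gives (M2), and the case $a=0$ gives the last assertion.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PROPDEF}]
Let $\sigma\in\DD^\circ$ and let $X$ be a marked K3 surface with period $\sigma$. By the definition of $\DD^\circ$, the walls through a point $\ell\in\HH^+$ are exactly the mutually orthogonal walls $c_a^\perp$ with $a\in I$. So there is a unique chamber $\KK_\ell$ which has $\ell$ in its closure and on which all these $c_a$ are positive. It contains
\begin{equation}\label{EQKAHLER}
\ell-\varepsilon\sum_{a\in I}c_a
\end{equation}
for small $\varepsilon>0$. The chamber $\KK_\ell$ is locally constant in $\ell$, so it is a single chamber $\KK$. Since $\gamma\KK_\ell=\KK_{\gamma\ell}$, it is $\Gamma$-stable.

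Change the marking by a sign and by reflections so that $\KK$ becomes the K\"ahler cone. Then (M3) holds, and (M1) follows from the Torelli theorem. For $a\in I$, the root $c_a$ is positive on $\KK$, hence effective. Its irreducible components are orthogonal to the nef class $\ell$, so they are $(-2)$-curves with classes among the $c_b$, $b\in I$. These classes are linearly independent, so $c_a$ is itself the class of a $(-2)$-curve. Thus $X$ is a model, and \eqref{EQKAHLER} is a K\"ahler class orthogonal to $T$.

Conversely, the K\"ahler cone of any model over $\sigma$ is $\KK$, by Lemma \ref{LEMNEF} and (M2). So the model is unique by the Torelli theorem, and (1) is proved.

Part (2) follows from (1) and Lemma \ref{LEMLOCAL}, applied to the $X_\sigma$ and to $X_0$. By (2), the set $Z_\gamma$ is closed and analytic in $\DD^\circ$, and it misses all points of $\DD^\circ$ close enough to $\sigma_0$. Since $\DD^\circ$ is connected and dense in $\DD$, we obtain (3).
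\end{proof}

\section{Proof of Proposition \ref{PROPREAL}}

Let $\sigma=[\delta+iy]\in\DD_\delta\cap\DD^\circ$ and let $X=X_\sigma$. We first construct a real structure on $X$ in the usual way \cite{Nik2}. Consider the involution
$$
\iota(x)=-x+(x\cdot\delta)\delta
$$
of $\Lambda$. It commutes with $\Gamma$, exchanges $\sigma$ and $\bar\sigma$, and is $-1$ on $T^\perp$. The conjugate surface $\overline X$ has period $\bar\sigma$, and its K\"ahler cone is the negative of that of $X$. By Proposition \ref{PROPDEF}(1) and the Torelli theorem, $\iota$ is induced by an antiholomorphic map $\phi:X\to X$.

The maps $\phi^2$ and $\phi\gamma\phi^{-1}\gamma^{-1}$ are holomorphic and act trivially on $\Lambda$. So $\phi$ is an involution commuting with $\Gamma$. The curve $\phi(C)$, with its complex orientation, has class $-\iota(c)=c$. So $\phi(C)=C$.

An antiholomorphic involution of $\PP^1$ is conjugate to $z\mapsto\bar z$ if it has a fixed point, and to $z\mapsto-1/\bar z$ if it has none. Its centralizer in $\PGL_2(\CC)$ is $\PGL_2(\RR)$ in the first case and $\SO(3)$ in the second.

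Since $\Lambda$ is unimodular and $\delta$ is primitive, the image of $\delta^\perp$ in $\Lambda/2\Lambda$ is the hyperplane orthogonal to $\delta$. As $c\notin2\Lambda$, we have $\delta+c\in2\Lambda$ if and only if $c\cdot x$ is even for all $x\in\Lambda$ with $\iota(x)=-x$. Proposition \ref{PROPREAL} is therefore a consequence of the following:

\begin{Proposition}\label{PROPPARITY}
The involution $\phi$ has a fixed point on $C$ if and only if there is $x\in\Lambda$ with $\iota(x)=-x$ and $c\cdot x$ odd.
\end{Proposition}

We prove two lemmas first. Let $F\subset X$ be the fixed locus of $\phi$, and let $\omega$ be the holomorphic $2$-form of class $\delta+iy$. Then $\phi^*\omega=\bar\omega$, so $\omega$ restricts to a real area form on the totally real surface $F$. We orient $F$ by this form, and we identify $H_2(X,\ZZ)$ with $\Lambda$.

\begin{Lemma}\label{LEMFIX}
The surface $F$ is nonempty and connected, and $[F]=3\delta$.
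\end{Lemma}

\begin{proof}
By the Lefschetz formula, $\chi(F)=2+\tr\iota=-18$. The class of a component of $F$ is fixed by $\iota$, so it is $m\delta$ for an integer $m$. The area of the component is $2m$, so $m>0$. Two components would then have nonzero intersection number. Hence $F$ is connected. Finally $[F]^2=-\chi(F)=18$, since $F$ is totally real.
\end{proof}

\begin{Lemma}\label{LEMSEP}
If $\phi$ has a fixed point on $C$, the circle $S=C\cap F$ does not separate $F$.
\end{Lemma}

\begin{proof}
The circle $S$ cuts $C$ into two discs $D_1$ and $D_2=\phi(D_1)$. Suppose that it also cuts $F$ into two pieces $F_1$ and $F_2$. Let $R_i=F_i\cup D_i$, a closed surface which we orient compatibly with $F_i$.

The surfaces $F$ and $C$ meet cleanly along $S$. So a tubular neighborhood of $S$ has normal coordinates $(u_1,u_2,u_3)$ in which $F$ and $C$ are the first two axes, $R_1$ consists of their positive halves, and $R_2$ consists of their negative halves. Pushing $R_1$ slightly in the direction $(1,1,0)$ makes it disjoint from $R_2$. Thus $[R_1]\cdot[R_2]=0$.

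On the other hand, $[R_i]-\iota[R_i]=\pm c$, that is,
$$
2[R_i]=m_i\delta\pm c,\hspace{12pt}\text{where } m_i=[R_i]\cdot\delta=\int_{F_i}\omega.
$$
Here we used that $\omega$ vanishes on $C$. The $m_i$ are positive integers, and $m_1+m_2=6$ by Lemma \ref{LEMFIX}. Hence $4[R_1]\cdot[R_2]=2m_1m_2\pm2>0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PROPPARITY}]
Suppose that $\phi$ has a fixed point on $C$. By Lemma \ref{LEMSEP}, there is an embedded circle $S'\subset F$ that meets $S$ transversely in a single point $p$. Since $X$ is simply connected, $S'$ bounds a smooth map $u$ of a disc to $X$. We may assume that $u$ leaves $S'$ in the direction $i\,TS'$, and that it is transverse to $C$ in the interior of the disc. Then $u$ and $\phi\circ u$ glue to a cycle whose class $x$ satisfies $\iota(x)=-x$. At $p$, the tangent planes of this cycle and of $C$ are the distinct complex lines spanned by $T_pS'$ and $T_pS$. So $p$ contributes $\pm1$ to $c\cdot x$. The other intersection points occur in pairs, one on each disc. Hence $c\cdot x$ is odd.

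Now suppose that $\phi$ has no fixed point on $C$, and let $\iota(x)=-x$. Let $L$ be a smooth Hermitian line bundle on $X$ with $c_1(L)=x$. Since $\phi^*L\cong\overline L$, the map $\phi$ lifts to an antilinear isometry $\psi$ of $L$. As $X$ is simply connected, $\psi^2=e^{i\vartheta}$ for a real function $\vartheta$. An antilinear isometry of a line has square $1$, so we may take $\vartheta=0$ at a point of $F$. Since $\psi$ commutes with $\psi^2$, the function $\vartheta+\vartheta\circ\phi$ takes values in $2\pi\ZZ$, and it is therefore $0$. It follows that $e^{-i\vartheta/2}\psi$ is an involution.

Thus $L|_C$, as a real vector bundle, is pulled back from $C/\phi$. The pullback of a generic section has an even number of zeros, all transverse. So $c\cdot x=\deg L|_C$ is even.
\end{proof}

\section{Proof of Theorem \ref{THM2}(2)}

Let $\OO=\ZZ[\sqrt{-n}]$. We choose $W$ so that $\DD$ uniformizes a modular curve, and then descend the action of $\Gamma$ to $k$.

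By Gauss's theorem, $8n-5$ is a sum of three odd squares. So for the set $P$ of Proposition \ref{PROPKUM}(5), there are odd integers $z_a$ $(a\in P)$, seven of them equal to $1$, with $\sum z_a^2=8n+2$. Put
$$
v=\sum_{a\in P}z_ac_a,\qquad W=\QQ v,\qquad w=\tfrac12(t_1+v)\in\Lambda.
$$
We write $\mathbb U$ for the hyperbolic plane, and $M(2)$ for a lattice $M$ with its form doubled.

\begin{Lemma}\label{LEMT}
For this $W$ we have $T\cong(\mathbb U\oplus\langle2N\rangle)(2)$, where $N=n(4n+1)$. Moreover, $c\cdot x$ is odd for some $x\in\Lambda$ orthogonal to $T$.
\end{Lemma}

\begin{proof}
We have $w\cdot c_a=-1$ for some $a$, while $T_0$ is primitive and orthogonal to $c_a$. Hence $T=T_0+\ZZ w$. In the basis $t_1,w,t_{\sqrt{-n}}$, its Gram matrix is twice
$$
\begin{bmatrix}2&1&0\\1&-2n&0\\0&0&2n\end{bmatrix}.
$$
In the even lattice defined by this matrix, $w+t_{\sqrt{-n}}$ is isotropic and has product $1$ with $t_1$. So that lattice splits off $\mathbb U$. Its determinant is $-2N$, which gives the first assertion.

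The square of a vector of $\Lambda$ modulo $4$ depends only on its class modulo $2\Lambda$. All squares in $T$ are divisible by $4$ and $c^2=-2$, so $c\notin T+2\Lambda$. Since $\Lambda$ is unimodular and $T$ is primitive, this is the second assertion.
\end{proof}

In a suitable basis $e,f,h$ of $\mathbb U\oplus\langle2N\rangle$, with $e^2=f^2=0$ and $e\cdot f=1$, the points of $\DD$ are
$$
\sigma=[e-N\tau^2f+\tau h],\qquad \operatorname{Im}\tau>0.
$$
Since $\dim\DD=1$, Proposition \ref{PROPDEF} shows that $\rho_\sigma$ is defined and injective for all but countably many $\tau$. We fix such a $\tau$ with $j(\tau)$ transcendental. Then $\tau$ is not quadratic, so $T$ is the transcendental lattice of $X=X_\sigma$.

Let $E_\tau=\CC/(\ZZ+\tau\ZZ)$. In standard bases $\alpha_i,\beta_i$ of $H^1$ of the two factors, the holomorphic $2$-form of $E_\tau\times E_{N\tau}$ is
$$
(\alpha_1+\tau\beta_1)(\alpha_2+N\tau\beta_2)=\alpha_1\alpha_2+N\tau^2\beta_1\beta_2+\tau(N\alpha_1\beta_2+\beta_1\alpha_2).
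$$
The classes $\alpha_1\alpha_2$, $-\beta_1\beta_2$ and $N\alpha_1\beta_2+\beta_1\alpha_2$ have the same Gram matrix as $e,f,h$. Therefore $X$ and $\Km(E_\tau\times E_{N\tau})$ have Hodge isometric transcendental lattices. A projective K3 surface of Picard number at least $12$ is determined by this Hodge lattice \cite[Corollary 16.3.8]{Huy}. So
$$
X\cong\Km(E_\tau\times E_{N\tau}).
$$

Let $k$, $E$ and $E'$ be as in the theorem. We may assume that $k$ is finitely generated. The modular polynomial of level $N$ is irreducible, so there is an embedding $k\subset\CC$ with $j(E)=j(\tau)$ and $j(E')=j(N\tau)$. Then $Y=\Km(E\times E')$ is a K3 surface over $k$ with $Y_\CC\cong X$, and we identify the two. The space $\NS(X)_\QQ$ is spanned by the sixteen exceptional curves of $Y$ and the images of $E\times0$, $0\times E'$ and the graph of the isogeny. These curves are defined over $k$. So $\Aut(\CC/k)$ acts trivially on $\NS(X)$.

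Let $\gamma\in\Gamma$, and let $\gamma'$ be a conjugate of $\gamma$ under $\Aut(\CC/k)$. The two automorphisms act in the same way on $\NS(X)$. Both preserve the holomorphic $2$-form, so both act trivially on $T$. Hence $\gamma'=\gamma$, and $\Gamma$ acts on $Y$ over $k$. The curve $C$ is the only curve in its class, so it is also defined over $k$.

Finally, since $Y(k)\ne\emptyset$, every class in $\NS(X)$ comes from a line bundle on $Y$. By Lemma \ref{LEMT}, one of them has odd degree on $C$. So $C\cong\PP^1_k$, and $\rho_\sigma$ embeds $\Gamma$ in $\PGL_2(k)$. \qed

\section{Proof of Theorem \ref{THM3}}

Let $\OO=\OO_d$, let $\Gamma=G$, and let $W$ be the space of all $G$-invariant vectors in $\bigoplus_{a\ne0}\QQ c_a$. By Corollary \ref{CORFAITH}, we only have to find $\delta\in T$ of square $2$ in the right class modulo $2\Lambda$. This comes down to two Diophantine equations.

\begin{Lemma}\label{LEMDIO}
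Suppose that $3\nmid d$. Then
\begin{equation}\label{EQ4}
8|\mu|^2-3z_1^2-12z_2^2=1
\end{equation}
has a solution with $\mu\in\OO$ and $z_1,z_2\in\ZZ$. If also $5\nmid d$, then
\begin{equation}\label{EQ3}
8|\mu|^2-15z^2=1
\end{equation}
has a solution with $\mu\in\OO$ and $z\in\ZZ$. In all solutions, $z_1$, $z_2$ and $z$ are odd.
\end{Lemma}

\begin{proof}
The last assertion follows by reducing modulo $8$.

We first solve the equations over $\ZZ_p$. Equation \eqref{EQ3} has a solution with $\mu=0$ for $p=2$, because $-15\equiv1\pmod 8$. It has one with $\mu\in\ZZ_p$ for $p\ge7$, because a unimodular binary form over $\ZZ_p$ represents every unit when $p$ is odd. For the same reason it has one with $z=0$ if $p\in\{3,5\}$ and $p\nmid d$. Taking $z_1=z_2=z$ solves \eqref{EQ4} for $p\ne5$. For $p=5$ there is a solution of \eqref{EQ4} with $\mu\in\ZZ_5$ and $z_2=0$.

A nondegenerate indefinite integral form in at least four variables represents every nonzero integer that it represents over all $\ZZ_p$ \cite[Chapter 9, Theorem 1.5]{Cas}. This settles \eqref{EQ4}.

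For \eqref{EQ3} we must rule out a spinor exception, and we use the standard argument (cf.\ \cite{SP}). Let $M=\OO\oplus\ZZ$ with the form $q=8|\mu|^2-15z^2$, let $V=M_\QQ$, and let $\theta$ be the spinor norm. Since $V$ is indefinite of dimension $3$, the map $\theta:\SO(V)\to\QQ^*/\QQ^{*2}$ is onto. Moreover, strong approximation holds: for every finite adele $(g_p)$ of $\SO(V)$ with all $\theta(g_p)=1$, there is $g\in\SO(V)$ with $g\in\SO(M_p)g_p$ for all $p$ \cite[101:8 and 104:4]{OM}.

By the Hasse--Minkowski theorem, there is $u\in V$ with $q(u)=1$. By the local solutions and Witt's theorem, there are $g_p\in\SO(V_p)$, almost all trivial, with $g_pu\in M_p$. The stabilizer $\SO(u^\perp)$ is the norm one torus of $L=\QQ(\sqrt{15d})$, and its element $\alpha/\bar\alpha$ has spinor norm $\operatorname{N}_{L/\QQ}(\alpha)$. The prime $3$ ramifies in $L$. So by class field theory, every idele of $\QQ$ has the form $r\operatorname{N}_{L/\QQ}(\alpha)\,\epsilon$, with $r\in\QQ^*$, $\alpha$ an idele of $L$, and $\epsilon\in\ZZ_3^*$.

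Write an idele representing $(\theta(g_p))$ in this form. Choose $b\in\SO(V)$ with $\theta(b)=r$. Since $M_3$ is unimodular, we can choose $k_3\in\SO(M_3)$ with $\theta(k_3)=\epsilon$. Put $k_p=1$ for $p\ne3$. The elements
$$
g_p'=k_p\,g_p\,(\alpha_p/\bar\alpha_p)\,b^{-1}
$$
have trivial spinor norm and send $bu$ into $M_p$. Strong approximation gives $g\in\SO(V)$ with $gbu\in M$, and this vector solves \eqref{EQ3}.
\end{proof}

We now write down $\delta$. In each case $\delta^2=2$ by Proposition \ref{PROPKUM}(2) and Lemma \ref{LEMDIO}, and we test $\delta+c$ with Proposition \ref{PROPKUM}(4).

\begin{enumerate}
\item[A.] Suppose that $d\equiv3\pmod8$ and $d\not\equiv35\pmod{40}$. Then $5\nmid d$. We take a solution of \eqref{EQ3} and put
$$
\delta=2t_\mu+z\sum_{a\ne0}c_a.
$$
Then $\delta+c\in2\Lambda$, so $G$ embeds in $\SO(3)$.

\item[B.] Suppose that $d\not\equiv3\pmod8$. Then $\OO$ has an ideal $\mathfrak p$ of norm $2$, and the $\mathfrak p$-torsion $B\subset A[2]$ is a $G$-stable subgroup of order $4$. We take a solution of \eqref{EQ4} and put
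$$
\delta=2t_\mu+z_1\sum_{a\in B\setminus\{0\}}c_a+z_2\sum_{a\notin B}c_a.
$$
Again $\delta+c\in2\Lambda$, so $G$ embeds in $\SO(3)$.

\item[C.] Suppose that $d\equiv7\pmod8$. Then $\bar{\mathfrak p}\ne\mathfrak p$, and the $\bar{\mathfrak p}$-torsion $B'$ is a second $G$-stable subgroup of order $4$, with $B\cap B'=0$. We take a solution of \eqref{EQ4} and put
$$
\delta=2t_\mu+z_1\sum_{a\in B\setminus\{0\}}c_a+2z_2\sum_{a\in B'\setminus\{0\}}c_a.
$$
Now $\delta+c\equiv\sum_{a\in B}c_a\not\equiv0\pmod{2\Lambda}$, so $G$ embeds in $\PGL_2(\RR)$.
\end{enumerate}
Cases A and B give the first assertion of Theorem \ref{THM3}, and case C gives the second. \qed

\end{document}
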